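\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\IC}{\operatorname{IC}}

\begin{document}

\title{Complex Reflection Groups and\\ Polynomial Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\small This section introduces reflection groups of polynomial automorphisms, recalls the linearization problem and states the results.}
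\vskip3mm

Let $Y=\A^n$ be complex affine space and let $R$ be its ring of polynomial functions.

\begin{defn}
An element $r\neq1$ of finite order in $\Aut(Y)$ is a \emph{reflection} if it fixes some irreducible hypersurface $H$ pointwise. We call $H$ a \emph{mirror} of $r$ and choose an irreducible equation $\alpha_H\in R$ for it. A \emph{polynomial reflection group} is a nontrivial finite subgroup $W\subset\Aut(Y)$ generated by reflections. A subgroup of $\Aut(Y)$ is \emph{linearizable} if it is conjugate in $\Aut(Y)$ to a subgroup of $GL(n,\C)$.
\end{defn}

The linear examples are the finite complex reflection groups.

\begin{thm}[Shephard--Todd \cite{ST}]\label{thm:ST}
An irreducible complex reflection group of rank $n$ is the symmetric group $\Sym_{n+1}$ in its standard representation, a monomial group $G(m,l,n)$ with $m\geq2$ and $l\mid m$, or one of $34$ exceptional groups. The exceptional groups of rank greater than $6$ are the Weyl groups of types $E_7$ and $E_8$. Those of rank at most $4$ have nontrivial centre.
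\end{thm}

In Opdam's lectures \cite{O}, the fake degrees and the Hecke algebra of a complex reflection group are studied through the Knizhnik--Zamolodchikov form $\sum_Ha_H\,d\log\alpha_H$. This form makes sense for any polynomial reflection group, and so do the regular orbit space, the braid group and the topological Hecke algebra of \cite{BMR}. One may therefore ask whether the linearity of the action is a hypothesis of the theory or a consequence of it. Does the list of Theorem~\ref{thm:ST} grow if polynomial actions are admitted?

This is a case of Kambayashi's linearization problem; see \cite{K}. For $n\leq2$ every finite group is linearizable, because of the amalgam structure of $\Aut(\A^2)$. For $n\geq3$ the classical positive results use a group of positive dimension. Bia{\l}ynicki-Birula \cite{BB} linearized tori of dimension $n$ and $n-1$. Kraft and Russell \cite{KR} completed the proof that every infinite reductive subgroup of $\Aut(\A^3)$ is linearizable, and they point out that the finite case is unknown. In higher dimensions there are finite groups which are not linearizable \cite{MP}.

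We shall see in Section~\ref{sec:root} that a polynomial reflection group $W$ always has a fixed point. We call $W$ \emph{irreducible} if it acts irreducibly on the tangent space at such a point. This tangent representation is then one of the groups of Theorem~\ref{thm:ST}, which we call the \emph{type} of $W$. Our main result is the following.

\begin{thm}[Linearization]\label{thm:main}
Let $W\subset\Aut(\A^n)$ be an irreducible polynomial reflection group. If $n\geq7$, assume that $W$ is not of type $\Sym_{n+1}$. Then $W$ is linearizable.
\end{thm}

The theorem covers the whole series $G(m,l,n)$, all $34$ exceptional groups, and every type in dimension at most $6$. Nothing is assumed about the degrees or the tameness of the automorphisms. We have not been able to remove the assumption on the symmetric groups. For them we have the next theorem, whose proof does not use the classification.

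\begin{thm}\label{thm:fibres}
An irreducible polynomial reflection group, of any type, is linearizable if and only if there is no algebraic surface in $\A^n$ on which all the $\alpha_H$ are constant.
\end{thm}

The plan is as follows. In Section~\ref{sec:root} the $\alpha_H$ are assembled into an equivariant map $\varphi:Y\to V$, where $V$ is a linear reflection representation. We have to show that $\varphi$ is an isomorphism. Smith theory computes the cohomology of $\varphi^{-1}(E)$ when $E$ is the fixed space of a $p$-group. These subspaces are too few, and in Section~\ref{sec:acyclic} we reach further ones by moving in pencils. In Section~\ref{sec:criteria} the cohomological information is turned into two criteria for isomorphism, by means of the results of Gabber and Loeser \cite{GL} on perverse sheaves on tori. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

Several of the ideas have predecessors. The argument with pencils is modelled on the Euler characteristic formula of Suzuki \cite{Su} and Zaidenberg for fibred affine surfaces. Liu, Maxim and Wang \cite{LMW1,LMW2} used perverse sheaves to characterize abelian and semi-abelian varieties by their topology, for proper Albanese maps; our maps are not known to be proper. Proposition~\ref{prop:cross} should be compared with Jelonek's theorem \cite{J} on embeddings of the union of the coordinate hyperplanes.

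\section{The root map}\label{sec:root}

{\small We attach to a polynomial reflection group a linear one, together with an equivariant map which preserves stabilizers.}
\vskip3mm

Cohomology has coefficients in $\C$. The Euler characteristic of a complex variety is the same with and without compact supports, so it is additive. We use the following standard facts about a finite group $G\subset\Aut(Y)$; see \cite{Br} for the last two.
\begin{itemize}
\item[(F1)] If $y\in Y^G$, then $G$ acts faithfully on $T_yY$, and $Y^G$ is smooth at $y$ with tangent space $(T_yY)^G$.
\item[(F2)] (Smith) If $G$ is a $p$-group, then $Y^G$ has the $\mathbb F_p$-cohomology of a point, and hence the $\C$-cohomology of a point.
\item[(F3)] (Lefschetz) For $g\in G$ we have $\chi(Y^g)=1$.
\end{itemize}
For a complex reflection group $G$ on a vector space $V$ we use two more.
\begin{itemize}
\item[(F4)] (Steinberg \cite{St}) The pointwise stabilizer of any subset of $V$ is generated by reflections.
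\item[(F5)] There is $g\in G$ with $V^g=V^G$. This follows from the formula $\sum_gt^{\dim V^g}=\prod_i(t+d_i-1)$ of \cite{ST}, in which the $d_i$ are the primitive degrees.
\end{itemize}

Let $W$ be a polynomial reflection group and $\mathcal A$ the set of mirrors of its reflections. Then $w\alpha_H\in\C^\times\alpha_{wH}$. Let $W_H$ be the pointwise stabilizer of $H$. By (F1), $H$ is smooth, and the character by which $W_H$ acts on $\C\alpha_H$ is faithful. Clearly
\begin{equation}\label{eq:div}
(r-1)R\subset\alpha_HR\qquad(r\in W_H).
\end{equation}
A reflection $r$ has only one mirror. Indeed, if $H$ and $H'$ are mirrors of $r$, then $\alpha_{H'}$ divides $(r-1)\alpha_H$, which is a nonzero scalar multiple of $\alpha_H$.

Let $U\subset R$ be the linear span of the $\alpha_H$. It is stable under $W$.

\begin{lem}\label{lem:span}
For $H\in\mathcal A$ and $r\in W_H$ we have $(r-1)U\subset\C\alpha_H$.
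\end{lem}

\begin{proof}
Fix coordinates on $Y$. For an orbit $C\subset\mathcal A$, let $U_C$ be the span of the $\alpha_H$ with $H\in C$, and let $\delta_C$ be the largest of their degrees. The space $U_C$ is $W$-stable and its elements have degree at most $\delta_C$.

Let $\delta_C\geq\delta_{C'}$, and choose $H\in C$ with $\deg\alpha_H=\delta_C$. For $r\in W_H$ and $f\in U_{C'}$, the polynomial $(r-1)f$ is divisible by $\alpha_H$ and has degree at most $\delta_{C'}$. So it lies in $\C\alpha_H$, and it is zero if $\delta_C>\delta_{C'}$. By conjugation both conclusions hold for every $H\in C$.

It remains to consider $r\in W_H$, $H\in C$ and $H'\in C'$ with $\delta_C<\delta_{C'}$. Let $1\neq r'\in W_{H'}$. We have just seen that $r'$ fixes $\alpha_H$. Hence $r'rr'^{-1}$ lies in $W_H$ and acts on $\alpha_H$ as $r$ does, so it equals $r$. Therefore $r$ preserves the unique mirror of $r'$, and $r\alpha_{H'}=c\alpha_{H'}$ for a scalar $c$. By \eqref{eq:div}, $c=1$.
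\end{proof}

\begin{defn}
Put $V=U^*$. The \emph{root map} $\varphi:Y\to V$ sends $y$ to evaluation at $y$.
\end{defn}

The root map is equivariant. By Lemma~\ref{lem:span}, a reflection with mirror $H$ acts on $V$ as a complex reflection with hyperplane $\ker\alpha_H$. Thus $V^W=0$, and hence $U^W=0$.

\begin{prop}\label{prop:root}
\begin{enumerate}
\item $Y^W$ is not empty. For $o\in Y^W$ the differential $d\varphi_o$ is surjective, and $W$ acts trivially on its kernel. In particular $W$ acts faithfully on $V$.
\item $Y^G=\varphi^{-1}(V^G)$ for every subgroup $G\subset W$.
\item If $\dim V=n$, then $\varphi^{-1}(0)$ is a single point.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By (F5) there is $w\in W$ with $V^w=0$, and by (F3) it fixes a point of $Y$. This point is mapped to $0$. So it lies on every mirror and is fixed by $W$.

Let $o$ be any fixed point of $W$. Then $\varphi(o)=0$, so $o$ lies on every mirror. The kernel $U_0$ of $U\to T_o^*Y$ is $W$-stable. It contains no $\alpha_H$, because the mirrors are smooth. Lemma~\ref{lem:span} gives $U_0\subset U^W=0$. By \eqref{eq:div} every reflection acts trivially on $T_o^*Y/U$. Faithfulness now follows from (F1).

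(ii) Only one inclusion needs proof. Put $v=\varphi(y)$. By (F4) it suffices to show that $y$ is fixed by each $r\in W$ which fixes $v$ and is a complex reflection on $V$. By (i), $r$ is a complex reflection on $T_oY$. So it has a mirror $H$ by (F1), and $V^r=\ker\alpha_H$. Hence $\alpha_H(y)=0$ and $ry=y$.

(iii) With $w$ as in (i) we have $\varphi^{-1}(0)=Y^W=Y^w$. This set is finite by (i), and it has Euler characteristic $1$.
\end{proof}

So $W$ is irreducible if and only if $V$ is irreducible of dimension $n$. \emph{We assume this from now until Section~\ref{sec:appl}.} Then $W$ is linearizable if and only if $\varphi$ is an isomorphism. Indeed, if $W$ is linear in some coordinates, then the $\alpha_H$ span the linear forms in these coordinates.

We give $V$ an invariant Hermitian product. A \emph{flat} is an intersection of reflection hyperplanes in $V$; we include $V$ itself. For a linear subspace $E\subset V$ we write $Y_E=\varphi^{-1}(E)$. By (F4) and (F5), each flat is the fixed space of an element of $W$. Therefore
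\begin{equation}\label{eq:euler}
Y_L\ \text{is smooth and}\ \chi(Y_L)=1\qquad\text{for every flat }L.
\end{equation}
We do not yet know that $Y_L$ is connected.

Let $W_L$ be the pointwise stabilizer of the flat $L$. We call $L$ \emph{irreducible} if $L=V$ or if $W_L$ acts irreducibly on $L^\perp$.

\begin{lem}\label{lem:irr}
\begin{enumerate}
\item If $E\neq0$ is a subspace of $V$, the reflection hyperplanes not containing $E$ have intersection $0$.
\item If $L\neq0$ is an irreducible flat, the irreducible flats of codimension one in $L$ have intersection $0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $I$ be this intersection. A reflection whose hyperplane does not contain $E$ fixes $I$ pointwise. Any other reflection fixes $E$ pointwise, so it permutes the hyperplanes in question. Thus $I$ is $W$-stable. Since $V^W=0$ we have $I\neq V$, and so $I=0$.

(ii) This is clear for $L=V$. Otherwise let $r$ be a reflection whose hyperplane contains neither $L$ nor $L^\perp$, and put $L'=L\cap V^r$. As a representation of $W_L$, the space $L'^\perp$ is the sum of the nontrivial irreducible representation $L^\perp$ and a trivial line. Since $r\in W_{L'}$ does not preserve $L^\perp$, the flat $L'$ is irreducible. By (i) with $E=L^\perp$, these flats $L'$ have intersection $0$.
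\end{proof}

\section{Acyclic subspaces}\label{sec:acyclic}

{\small We study the subspaces of $V$ whose inverse image has the cohomology of an affine space. This property spreads along pencils.}
\vskip3mm

By Proposition~\ref{prop:root} there are an open ball $\Delta\subset V$ with centre $0$ and a holomorphic section $\sigma:\Delta\to Y$ of $\varphi$ with open image.

\begin{defn}
A subspace $E\subset V$ is \emph{acyclic} if $H_c^*(Y_E)$ has total dimension $1$. A flat $L$ is \emph{straight} if $Y_L\to L$ is an isomorphism.
\end{defn}

Every subspace of a straight flat is acyclic. If a flat $L$ is acyclic, then the smooth variety $Y_L$ is connected.

\begin{lem}\label{lem:smith}
The subspace $0$ is acyclic, and so is $V^G$ for every subgroup $G\subset W$ of prime power order. In particular $V$ and the reflection hyperplanes are acyclic.
\end{lem}

\begin{proof}
Use Proposition~\ref{prop:root}, (F1), (F2) and Poincar\'e duality.
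\end{proof}

Let $L$ be a flat such that $Y_L$ is connected. Then $Y_L$ is a smooth irreducible affine variety of dimension $\dim L$. We define the constructible complex $K_L$ on $L$ as the cone of the trace morphism:
\begin{equation}\label{eq:cone}
R\varphi_!\C_{Y_L}\longrightarrow\C_L\longrightarrow K_L\stackrel{+1}{\longrightarrow}.
\end{equation}

\begin{lem}\label{lem:K}
A subspace $E\subset L$ is acyclic if and only if $H_c^*(E,K_L)=0$.
\end{lem}

\begin{proof}
By base change, the trace induces a map $H_c^*(Y_E)\to H_c^*(E)$, which is an isomorphism exactly when $H_c^*(E,K_L)=0$. Its composite with $H_c^*(\sigma(E\cap\Delta))\to H_c^*(Y_E)$ is the natural isomorphism $H_c^*(E\cap\Delta)\to H_c^*(E)$. So it is always surjective, and its target has dimension $1$.
\end{proof}

\begin{prop}[Pencils]\label{prop:pencil}
Let $E_0\subset E_1$ be acyclic subspaces of $V$ with $\dim E_1/E_0=2$. If three of the subspaces strictly between $E_0$ and $E_1$ are acyclic, then all of them are.
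\end{prop}

\begin{proof}
These subspaces form a projective line $\PP^1$. Put
\[
Z=\{(v,E)\in E_1\times\PP^1;\ v\in E\},\qquad N=R{\rm pr}_{2!}\,{\rm pr}_1^*K_V.
\]
The stalk of $N$ at $E$ computes $H_c^*(E,K_V)$, so three stalks vanish. The variety $Z$ is the disjoint union of $E_0\times\PP^1$ and a copy of $E_1\setminus E_0$. On both pieces ${\rm pr}_1^*K_V$ has no compactly supported cohomology. Hence $H^*(\PP^1,N)=0$.

In the spectral sequence with terms $H^a(\PP^1,\mathcal H^bN)$, only $a=0,1,2$ occur, so no differential meets the column $a=1$. Thus each sheaf $\mathcal F=\mathcal H^bN$ has $H^1(\PP^1,\mathcal F)=0$. Let $\mathcal F'$ be the quotient of $\mathcal F$ by its sections with finite support, and let $k$ be its generic rank. Then $H^1(\PP^1,\mathcal F')=0$. All stalks of $\mathcal F'$ have dimension at most $k$, and three of them vanish. Therefore
\[
0\leq\chi(\PP^1,\mathcal F')=2k-\sum_{t\in\PP^1}(k-\dim\mathcal F'_t)\leq-k.
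\]
So $k=0$, and every $\mathcal H^bN$ has finite support. Now $H^*(\PP^1,N)=0$ forces $N=0$.
\end{proof}

\section{Two criteria for straightness}\label{sec:criteria}

{\small If a flat is not straight, the complex \eqref{eq:cone} has a perverse constituent of one of two kinds. We give two situations in which both kinds are impossible, and we prove Theorem~\ref{thm:fibres}.}
\vskip3mm

By a \emph{constituent} of a constructible complex we mean a composition factor of one of its perverse cohomology sheaves. The following facts are due to Gabber and Loeser \cite{GL} in the $\ell$-adic setting. For complex coefficients see \cite[Section 3]{LMW1} and \cite{LMW2}.

\begin{thm}[Gabber--Loeser, Liu--Maxim--Wang]\label{thm:GL}
Let $\TT$ be a complex algebraic torus.
\begin{enumerate}
\item If a constructible complex $N$ on $\TT$ has $H_c^*(\TT,N)=0$, then so does each of its constituents.
\item Every perverse sheaf $P$ on $\TT$ has $\chi(\TT,P)\geq0$.
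\item If $P$ is simple and $\chi(\TT,P)=0$, then
\[
P\simeq\mathcal L\otimes\pi^*P'[\dim S].
\]
Here $S\subset\TT$ is a subtorus of positive dimension, $\pi:\TT\to\TT/S$ is the projection, $\mathcal L$ is a local system of rank one, and $P'$ is perverse with $\chi(\TT/S,P')\neq0$.
\end{enumerate}
\end{thm}

Part (i) is a consequence of the exactness of the Mellin transform \cite[Theorem 3.2]{LMW1}, as follows. The Mellin transform $M(N)$ is a bounded complex with finitely generated cohomology over $\C[\pi_1(\TT)]$, and its derived fibre at the trivial character computes $H^*(\TT,N)$. By Nakayama's lemma, this cohomology vanishes if and only if the localization of $M(N)$ at that character vanishes. The functor $M$ takes perverse sheaves to modules in degree $0$, so the latter property passes to constituents. Verdier duality gives the statement with compact supports.

\begin{lem}\label{lem:const}
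Let $L$ be a flat which is not straight, with $Y_L$ connected. Let $L^\circ$ be the complement in $L$ of finitely many linear hyperplanes of $L$. Then $K_L|_{L^\circ}$ has a constituent $P$ of one of the following kinds.
\begin{itemize}
\item[{\rm(a)}] $P=\IC(\rho)$, where $\rho$ is a nonconstant irreducible local system on a dense Zariski open set $\Omega\subset L^\circ$, and $\rho$ has a nonzero section over $\Omega\cap\Delta$.
\item[{\rm(b)}] $P$ is the intersection complex with constant coefficients of $F\cap L^\circ$, where $F\subset L$ is an irreducible hypersurface not containing $0$.
\end{itemize}
\end{lem}

\begin{proof}
The map $Y_L\to L$ is dominant, because its image contains $L\cap\Delta$. Over a dense Zariski open set $\Omega\subset L^\circ$ it is a connected covering, say of degree $d$.

Suppose $d>1$. Over $\Omega$ we have $K_L=\rho_0[1]$, where $\rho_0$ is the kernel of the trace $\varphi_*\C\to\C$. The local system $\rho_0$ is semisimple, and it has no constant summand since the covering is connected. Let $e$ be the characteristic function of the sheet $\sigma(\Omega\cap\Delta)$. Then $e-1/d$ is a nonzero section of $\rho_0$ over $\Omega\cap\Delta$. Its projection to some irreducible summand $\rho$ is nonzero. This gives (a).

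Suppose $d=1$. Then $\C[L]\subsetneq\C[Y_L]\subset\C(L)$. So some $h\in\C[Y_L]$ has a pole along an irreducible hypersurface $F\subset L$. Write $h=a/b$ in lowest terms. A point with $b=0$ and $a\neq0$ is not in the image of $Y_L$. Thus a dense Zariski open part of $F$ is missed, and in particular $0\notin F$. There is consequently a Zariski open set $\Omega'\subset L^\circ$, meeting $F$ in a nonempty smooth variety, such that $\varphi^{-1}(\Omega')\to\Omega'\setminus F$ is an isomorphism. On $\Omega'$ the complex $K_L$ is the constant sheaf on $F\cap\Omega'$. This gives (b).
\end{proof}

\begin{prop}\label{prop:cross}
Let $L$ be a flat with a basis such that all coordinate subspaces, including $L$ itself, are acyclic. Then $L$ is straight.
\end{prop}

The coordinate subspaces need not be flats, and their inverse images are not assumed to be smooth.

\begin{proof}
Suppose that $L$ is not straight. Let $\TT=L^\circ$ be the torus on which no coordinate vanishes, and take $P$ as in Lemma~\ref{lem:const}. By Lemma~\ref{lem:K} and induction on dimension, $K_L$ has no compactly supported cohomology on any orbit of $\TT$ in $L$. By Theorem~\ref{thm:GL}(i), $H_c^*(\TT,P)=0$. So $P$ has the form described in Theorem~\ref{thm:GL}(iii).

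The local system $\mathcal L$ is not trivial on $S$. Otherwise $\mathcal L=\pi^*\mathcal L'$, and since $\TT\simeq S\times\TT/S$ we would have, up to shift,
\[
H_c^*(\TT,P)\simeq H_c^*(S)\otimes H_c^*(\TT/S,\mathcal L'\otimes P').
\]
This is nonzero, because twisting by $\mathcal L'$ does not change the Euler characteristic of $P'$. Hence there is a circle subgroup of $S$ along which $\mathcal L$ has monodromy $c\neq1$. On every orbit of this circle, each cohomology sheaf of $P$ is a local system with scalar monodromy $c$. It therefore has no nonzero section on the orbit.

In case (b), the support of $P$ is stable under $S$, and so is its smooth locus. There $P$ is a shifted constant sheaf, which is a contradiction.

In case (a), the lowest cohomology sheaf of $P$ is $j_*\rho$, where $j:\Omega\to\TT$ is the inclusion. It has a section over $\TT\cap\Delta$ which vanishes nowhere on the connected set $\Omega\cap\Delta$. The orbit of a point of $\Omega$ close enough to $0$ lies in $\TT\cap\Delta$. This is again a contradiction.
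\end{proof}

The second criterion asks for no acyclicity of smaller subspaces. It uses \eqref{eq:euler} and the irreducibility of $W$ instead.

\begin{prop}\label{prop:small}
Let $L$ be a flat with $Y_L$ connected. If all fibres of $Y_L\to L$ have dimension at most $1$, then $L$ is straight.
\end{prop}

\begin{proof}
Suppose not, and put $k=\dim L\geq1$. Let $\mathcal A'$ be the set of $H\in\mathcal A$ with $\alpha_H|_L\neq0$. These linear forms embed $L$ in $\C^{\mathcal A'}$. The complement $L^\circ$ of the smaller flats is the intersection of $L$ with the torus $\TT=(\C^\times)^{\mathcal A'}$. It is closed in $\TT$, so perverse sheaves on $L^\circ$ may be regarded as perverse sheaves on $\TT$.

Let $N$ be the restriction of $R\varphi_!\C_{Y_L}[k]$ to $L^\circ$. Since $\varphi$ is affine, $N$ has no perverse cohomology in negative degrees \cite[4.1]{BBD}. The sheaves $R^i\varphi_!\C_{Y_L}$ vanish for $i>2$. For $i=1,2$ they are supported on the locus of one-dimensional fibres, which has dimension at most $k-2$. So $N$ is perverse. By \eqref{eq:euler} and inclusion--exclusion over the flats in $L$,
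\[
(-1)^k\chi(L^\circ,N)=\chi(\varphi^{-1}(L^\circ))=\chi(L^\circ)=0.
\]
By Theorem~\ref{thm:GL}(ii), every constituent of $N$ has Euler characteristic $0$.

Take $P$ as in Lemma~\ref{lem:const}. It is not $\C_{L^\circ}[k]$, so by \eqref{eq:cone} it is a constituent of $N$. Thus Theorem~\ref{thm:GL}(iii) applies to $P$ and gives a subtorus $S$.

We claim that $S$ is the group of scalars. Let $\lambda$ be a one-parameter subgroup of $S$, and let $v$ be in the support of $P$. Write $\lambda(t)v=\sum_it^iv_i$, where $i$ runs over the weights of $\lambda$ on $\C^{\mathcal A'}$. The support is stable under $S$, so every $v_i$ lies in $L$. Every $v_i$ is nonzero, because no coordinate of $v$ vanishes. If there were two weights $i\neq i'$, each reflection hyperplane would contain $v_i$ or $v_{i'}$. This contradicts Lemma~\ref{lem:irr}(i), and the claim follows.

In case (b), $F$ is now a cone, contrary to $0\notin F$. In case (a), we may enlarge $\Omega$ to the full locus in $L^\circ$ on which $P$ is a shifted local system, and the given section extends. This locus is stable under scalars. So the inclusion of $\Omega\cap\Delta$ in $\Omega$ is a homotopy equivalence, and $\rho$ has a nonzero global section. But $\rho$ is irreducible and nonconstant.
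\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
The condition says that all fibres of $\varphi$ have dimension at most $1$. It holds if $\varphi$ is an isomorphism. The converse is Proposition~\ref{prop:small} with $L=V$.
\end{proof}

\section{Linearization}\label{sec:proof}

{\small We prove Theorem~\ref{thm:main}. Up to rank $6$ we use induction on flats. In higher rank we construct an acyclic system of coordinate subspaces in $V$.}
\vskip3mm

\begin{lem}\label{lem:p}
An irreducible complex reflection group of rank at most $4$ has a subgroup of prime power order which fixes no nonzero vector.
\end{lem}

\begin{proof}
If the centre is nontrivial, take a central element of prime order; it is a scalar. By Theorem~\ref{thm:ST} this leaves $\Sym_3$, $\Sym_4$, $\Sym_5$ and groups $G(m,l,k)$ with $m,k\geq2$. In the three symmetric groups take a cycle of maximal length. In $G(m,l,k)$ choose a prime $p\mid m$, and take the diagonal matrices of determinant $1$ whose entries are $p$-th roots of unity.
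\end{proof}

\begin{prop}\label{prop:six}
If $n\leq6$, then $V$ is straight.
\end{prop}

\begin{proof}
For $n=1$ use Proposition~\ref{prop:small}. For $n\geq2$ we show, by induction on $k\geq2$, that every irreducible flat $L$ of dimension $k$ is straight. Such a flat has codimension at most $4$. So it is acyclic by Lemmas~\ref{lem:p} and~\ref{lem:smith}.

If $k=2$, then $Y_L$ is an irreducible surface dominating $L$, and Proposition~\ref{prop:small} applies.

Let $k>2$. By Lemma~\ref{lem:irr}(ii), $L$ has a basis whose coordinate hyperplanes are irreducible flats. They are straight by induction. Hence all coordinate subspaces are acyclic, and Proposition~\ref{prop:cross} applies.
\end{proof}

\begin{prop}\label{prop:monomial}
If $W$ is of type $G(m,l,n)$ with $m\geq2$ and $n\geq3$, then $V$ is straight.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_n$ be the usual coordinates on $V$. We apply Proposition~\ref{prop:cross}, using only the subgroup $G(m,m,n)$ of $W$. Choose a prime $p\mid m$. If $|I|\geq2$, the subspace $\{x_i=0,\ i\in I\}$ is the fixed space of a diagonal $p$-group, as in the proof of Lemma~\ref{lem:p}. So it is acyclic. By symmetry it remains to show that the hyperplane $x_1=0$ is acyclic.

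Let $m\geq3$. The pencil of hyperplanes containing $\{x_1=x_2=0\}$ includes the $m$ reflection hyperplanes $x_1=\zeta x_2$, $\zeta^m=1$. Proposition~\ref{prop:pencil} gives the result.

Let $m=2$. Put $L=\{x_1=x_2=x_3=0\}$; both $L$ and $V$ are acyclic. We identify the subspaces strictly between them with the points and lines of the projective plane with coordinates $(x_1:x_2:x_3)$. The six lines $x_i=\pm x_j$ and the three coordinate points are acyclic. So are the four points $(1:\pm1:\pm1)$, each of which is the fixed space of an element of order $3$. We apply Proposition~\ref{prop:pencil} three times.
\begin{enumerate}
\item The line $x_2=x_3$ contains the acyclic points $(1:0:0)$, $(1:1:1)$ and $(1:-1:-1)$. So all its points are acyclic, among them $z=(0:1:1)$.
\item Each point $(1:\pm1:\pm1)$ lies on three of the six lines. So every line through one of these points is acyclic.
\item The three lines $x_2-x_3=cx_1$ with $c=0,2,-2$ pass through $z$, and they are acyclic by (ii). So every line through $z$ is acyclic.
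\end{enumerate}
The line $x_1=0$ passes through $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:ST} and the last two propositions, only the types $E_7$ and $E_8$ remain. These root systems contain $D_6\times A_1$ and $D_8$ respectively, so they contain $n$ mutually orthogonal roots. In the basis formed by these roots, every coordinate subspace is the fixed space of a $2$-group. Lemma~\ref{lem:smith} and Proposition~\ref{prop:cross} show that $V$ is straight.
\end{proof}

\section{Applications}\label{sec:appl}

{\small We record some consequences and say exactly what remains open.}
\vskip3mm

For the simply laced Weyl groups the hypothesis can be put in a form that does not mention a fixed point.

\begin{cor}
Let $W$ be a Weyl group of type $A_n$ with $n\leq6$, of type $D_n$ with $n\geq4$, or of type $E_n$ with $n=6,7,8$. Suppose that $W$ acts faithfully on $\A^n$ by polynomial automorphisms, and that one Coxeter generator fixes a hypersurface pointwise. Then the action is conjugate to the reflection representation.
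\end{cor}

\begin{proof}
The generators are conjugate, so they are all reflections. By Proposition~\ref{prop:root}, $W$ acts faithfully on $V$, with the generators acting as unitary reflections of order $2$. The orders of the pairwise products are $2$ or $3$, and the Coxeter graph is a tree. So the $n$ roots can be scaled to have the Cartan matrix as their Gram matrix. Since $\dim V\leq n$, the space $V$ is the reflection representation. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}
Every finite subgroup $G\subset\Aut(\A^n)$ which contains a group $W$ as in Theorem~\ref{thm:main} is linearizable.
\end{cor}

\begin{proof}
Let $U'$ be the span of the equations of the mirrors of all reflections in $G$. It is $G$-stable and contains $U$. By Proposition~\ref{prop:root}(i), applied to the group generated by these reflections, $\dim U'\leq n$. So $U'=U$. By the theorem, a basis of $U$ is a coordinate system, and $G$ acts linearly in it.
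\end{proof}

For the groups of Theorem~\ref{thm:main}, the question raised in the introduction is thus answered. The ring $R^W$ is a polynomial ring, $R$ is free over it, and $R=\operatorname{Sym}(U)$ has a canonical $W$-stable grading. The minimal $\tau$-matrices, the fake degrees, the braid group and the Hecke algebra of \cite{O} are those of the tangent representation at the fixed point.

Finally we return to the symmetric groups.

\begin{prop}
Let $W\subset\Aut(\A^n)$ be an irreducible polynomial reflection group of type $\Sym_{n+1}$. Then $W$ is linearizable if and only if, for each $k$ with $2\leq k\leq n-1$ which is not a prime power, the fixed locus of a $k$-cycle has the rational cohomology of a point.
\end{prop}

\begin{proof}
The condition is clearly necessary. The irreducible flats $L\neq V$ of dimension at least $2$ are the fixed spaces of the $k$-cycles with $2\leq k\leq n-1$. Under the stated condition they are all acyclic, by Lemma~\ref{lem:smith} when $k$ is a prime power. This is all that the induction in Proposition~\ref{prop:six} requires.
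\end{proof}

\begin{rem}
The first case left open is therefore $\Sym_8$ acting on $\A^7$. There the fixed locus of a $6$-cycle is smooth and has Euler characteristic $1$ by \eqref{eq:euler}, but we cannot show that it is rationally acyclic.
\end{rem}

\end{document}
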